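\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsthm,mathrsfs}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Orth}{\operatorname{O}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\rt}{\mathrm{t}}
\newcommand{\s}{\mathrm{s}}
\newcommand{\Gm}{{\mathbb G}_{\mathrm{m}}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
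\newcommand{\A}{{\mathbb A}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\OOO}{{\mathscr O}}
\renewcommand{\emptyset}{\varnothing}
\newcommand{\xref}[1]{\textup{\ref{#1}}}
\renewcommand{\theenumi}{(\roman{enumi})}
\renewcommand{\labelenumi}{\textup{\theenumi}}

\makeatletter
\@addtoreset{equation}{subsection}
\makeatother
\renewcommand{\theequation}{\arabic{section}.\arabic{subsection}.\arabic{equation}}

\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem*{mcor}{Corollary}
\swapnumbers
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{scor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{srem}[equation]{Remark}

\title[Minimal compactifications: Universality]{Minimal compactifications of affine space: arbitrary moduli and arbitrary automorphism groups}
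\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hirzebruch asked for a classification of the smooth compactifications $(X,D)$ of affine space with $b_2(X)=1$. We show that, as the dimension grows, this problem contains the orbit problem of every linear action of an algebraic group on a projective space, stabilizers included.

In particular, every linear algebraic group is the automorphism group of such a pair $(X,D)$, and the classification of these pairs contains that of all embedded projective schemes. The varieties $X$ are Kronecker moduli spaces. The boundary divisors $D$ are attached to fat points of a projective space, and we prove that the pair remembers the fat point.
\end{abstract}
\maketitle

\setcounter{tocdepth}{2}\tableofcontents

\section*{Introduction}
We work over an algebraically closed field $\Bbbk$ with $\operatorname{char}\Bbbk=0$.
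A \emph{minimal compactification} of $\A^N$ is a pair $(X,D)$ where $X$ is a smooth projective variety and $D\subset X$ is a prime divisor with $X\setminus D\cong\A^N$. Then $X$ is a Fano variety and $\Pic(X)=\ZZ\cdot[D]$. An isomorphism $(X,D)\to (X',D')$ is an isomorphism $X\to X'$ which sends $D$ to $D'$.

Problem~27 on Hirzebruch's list \cite{Hir54} asks for all compactifications of $\CC^N$ with $b_2=1$. For $N=3$ the projective ones are classified \cite{PS88,Pro91,Fur93}. For $N=4$ those of Fano index at least three form a finite list \cite{Pro94}. Prokhorov and Zaidenberg \cite{PZ18} found that the Fano--Mukai fourfolds of genus $10$, which depend on one parameter, compactify $\A^4$ as well. In \cite{PZ22} they showed that exactly four groups occur as automorphism groups of these fourfolds. This raises the question of which moduli and which groups are possible in arbitrary dimension.

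The group $\Aut(X,D)$ is always linear algebraic. Our main result says that there is no other restriction on the groups, and that the moduli are at least as complicated as any problem of invariant theory.

\begin{mthm}
\label{thm:A}
Let $G$ be a linear algebraic group and let $S=\PP(R)$ be the projective space of lines in a finite-dimensional $G$-module $R\neq 0$. There exist a smooth Fano variety $X$ with $\Pic(X)=\ZZ\cdot L$, a closed embedding $G\subset\Aut(X)$, and an injective $G$-equivariant morphism $S\to|L|$, $s\mapsto D_s$, with the following properties.
\begin{enumerate}
\item
\label{thm:A:i}
For every $s\in S$ the pair $(X,D_s)$ is a minimal compactification of affine space.
\item
\label{thm:A:ii}
For $s,s'\in S$ the isomorphisms $(X,D_s)\to(X,D_{s'})$ are exactly the elements $g\in G$ with $gs=s'$. In particular, $\Aut(X,D_s)$ is the stabilizer of $s$ in $G$.
\end{enumerate}
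\end{mthm}

The group $G$ need not be connected or reductive, and it need not act effectively on $S$. Here are three special cases.

\begin{mcor}
$\,$
\begin{enumerate}
\item
\label{cor:i}
Every linear algebraic group is the automorphism group of a minimal compactification of affine space.
\item
\label{cor:ii}
Fix $k$ and a Hilbert polynomial. To the closed subschemes $Y\subset\PP^k$ with this Hilbert polynomial one can assign minimal compactifications $(X,D_Y)$, with $X$ independent of $Y$, so that the isomorphisms $(X,D_Y)\to(X,D_{Y'})$ are the projective equivalences $Y\to Y'$.
\item
\label{cor:iii}
Every projective variety is the base of an algebraic family of pairwise non-isomorphic minimal compactifications with trivial automorphism groups.
\end{enumerate}
\end{mcor}

Thus Hirzebruch's problem is wild. For instance, by \ref{cor:ii} it contains the classification of the curves of any genus $g\ge2$ together with their automorphisms.

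Theorem~\ref{thm:A} comes from an explicit construction. For $n\ge3$ and $d\ge2$ let $X_{n,d}$ be the moduli space of stable $(d+1)\times d$ matrices of linear forms on $\PP^{n-1}$. This \emph{Kronecker moduli space} is a smooth Fano variety of Picard number one, index $n$, and dimension
\[
N=(n-2)d(d+1).
\]
By a \emph{fat point} we mean any closed subscheme supported at a single point. To a fat point $Z\subset\PP^{n-1}$ of length $d+1$ we attach the divisor $D_Z\subset X_{n,d}$ of matrices whose $d+1$ maximal minors become linearly dependent on $Z$.

\begin{mthm}
\label{thm:B}
Let $X=X_{n,d}$, and let $Z,Z'\subset\PP^{n-1}$ be fat points of length $d+1$.
\begin{enumerate}
\item
\label{thm:B:i}
One has $(X\setminus D_Z)\times\A^d\cong\A^{N+d}$. If the embedding dimension of $Z$ is at most $n-2$, then $X\setminus D_Z\cong\A^N$, and so $(X,D_Z)$ is a minimal compactification.
\item
\label{thm:B:ii}
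If $Z$ is not contained in a line and $D_Z=D_{Z'}$, then $Z=Z'$.
\item
\label{thm:B:iii}
Let $n\ge4$ or $d\ge4$. If $Z$ is not contained in a line, then the isomorphisms $(X,D_Z)\to(X,D_{Z'})$ are exactly the elements of $\PGL_n(\Bbbk)$ which send $Z$ to $Z'$.
\end{enumerate}
\end{mthm}

In subsection~\ref{ss:examples} we apply Theorem~\ref{thm:B} to jets of plane curves, which gives arbitrarily many moduli already in index three, and to abstract local algebras.

Let us compare with earlier work. Affine spaces inside Kronecker moduli spaces were obtained as open Bia{\l}ynicki-Birula cells by Boos and Franzen \cite{BF20} for the dimension vectors $(2,2r+1)$, and by Meng \cite{Men24} for the sixfold $X_{3,2}$. Such cells are stable under a nontrivial torus, so they cannot give Theorem~\ref{thm:A}. Hassett and Tschinkel \cite{HT99} related local algebras to vector group actions on projective space. There the action varies, while the pair is always $(\PP^N,\PP^{N-1})$. At the opposite extreme from our results, a K\"ahler compactification of $\CC^N$ whose boundary is a smooth connected divisor is $\PP^N$ \cite{LZ24}; see also \cite{Pet24}.

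Florence \cite{Flo23} realized every linear algebraic group as the automorphism group of a smooth projective variety; see \cite{BS22} for the neutral components. His varieties are blowups of projective spaces, hence have Picard number at least two. Like him, we first present the group as the stabilizer of a subscheme of a projective space. The assignment $Z\mapsto D_Z$ then replaces the blowup and keeps the Picard number equal to one.

Our results concern the pairs $(X,D)$. The varieties $X_{n,d}$ themselves are infinitesimally rigid \cite{BBFPR25}, and we do not decide which groups occur as $\Aut(X)$ for a Fano variety $X$ of Picard number one.

Section~\ref{sec:prelim} contains the facts on Kronecker moduli spaces that we need and the definition of $D_Z$. We prove Theorem~\ref{thm:B} in Section~\ref{sec:fat}, and we deduce Theorem~\ref{thm:A} and its corollary in Section~\ref{sec:aut}.

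\section{Preliminaries}
\label{sec:prelim}
Fix integers $n\ge3$ and $d\ge2$ and vector spaces $V$, $E$, $F$ of dimensions $n$, $d$, $d+1$. We write $\PP=\Proj\Sym V\cong\PP^{n-1}$, so that $V$ is the space of linear forms on $\PP$.

\subsection{Kronecker moduli spaces}
\label{ss:Kronecker}
The group $\Gamma=(\GL(E)\times\GL(F))/\Gm$, where $\Gm$ is the diagonal subgroup of scalars, acts on
\[
M=\Hom(E,F\otimes V)\qquad\text{via}\qquad (a,b)\cdot\varphi=(b\otimes\id_V)\circ\varphi\circ a^{-1}.
\]
The character group of $\Gamma$ is generated by $\chi(a,b)=(\det b)^d(\det a)^{-d-1}$. Let $\Bbbk[M]_{\chi^k}$ be the space of polynomials $h$ with $h(\gamma\varphi)=\chi(\gamma)^kh(\varphi)$ for all $\gamma\in\Gamma$. They are homogeneous of degree $kd(d+1)$. Let $M^{\s}\subset M$ be the open set where at least one such polynomial with $k>0$ does not vanish. For the following facts see \cite{Dre87,Kin94} and \cite[Section~3 and Corollary~5.2]{FRS21}.

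\begin{prop}
\label{prop:Kronecker}
$\,$
\begin{enumerate}
\item
\label{prop:Kronecker:i}
One has $\varphi\notin M^{\s}$ if and only if $\varphi(E')\subset F'\otimes V$ for some subspaces $E'\subset E$ and $F'\subset F$ with $\dim E'=\dim F'>0$.
\item
\label{prop:Kronecker:ii}
The quotient $\pi\colon M^{\s}\to X=X_{n,d}$ is a principal $\Gamma$-bundle over a smooth projective variety of dimension $N=(n-2)d(d+1)$.
\item
\label{prop:Kronecker:iii}
The character $\chi$ defines an ample generator $L$ of $\Pic(X)\cong\ZZ$. One has $-K_X=nL$ and $H^0(X,kL)=\Bbbk[M]_{\chi^k}$.
\end{enumerate}
\end{prop}

By \ref{prop:Kronecker:iii}, every member of $|L|$ is a prime divisor. The locus in \ref{prop:Kronecker:i} with $\dim E'=i$, $1\le i\le d$, has codimension at least
\[
ni(d+1-i)-i(d-i)-i(d+1-i)=(n-2)i(d+1-i)+i\ge d+1.
\]
Hence
\begin{equation}
\label{eq:codim}
\operatorname{codim}_M(M\setminus M^{\s})\ge3.
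\end{equation}
The action of $\GL(V)$ on $M$ commutes with $\Gamma$ and induces an action of $\PGL(V)$ on $X$.

\subsection{Maximal minors}
\label{ss:minors}
Choose bases $e_1,\dots,e_d$ of $E$ and $f_0,\dots,f_d$ of $F$. For $\varphi\in M$ define a linear map $\mu_\varphi\colon F\to\Sym^dV$ by
\[
f\wedge\varphi(e_1)\wedge\dots\wedge\varphi(e_d)=\mu_\varphi(f)\,f_0\wedge\dots\wedge f_d.
\]
Up to sign, the forms $\mu_\varphi(f_i)$ are the maximal minors of $\varphi$. The definition gives
\begin{equation}
\label{eq:syzygy}
\sum_i\mu_\varphi(f_i)\,v_i=0\qquad\text{whenever}\qquad \sum_i f_i\otimes v_i\in\varphi(E),
\end{equation}
and
\begin{equation}
\label{eq:transform}
\mu_{(a,b)\cdot\varphi}\circ b=\frac{\det b}{\det a}\,\mu_\varphi.
\end{equation}
Let $Y_\varphi\subset\PP$ be the set of common zeros of the maximal minors. It depends only on the $\Gamma$-orbit of $\varphi$, so the notation $Y_\xi$ makes sense for $\xi\in X$. The next lemma is classical.

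\begin{lem}
\label{lem:HB}
There is a dense open subset $X^\circ\subset X$ such that $Y_\xi$ has codimension two for $\xi\in X^\circ$, and $Y_\xi\ne Y_{\xi'}$ for distinct $\xi,\xi'\in X^\circ$.
\end{lem}

\begin{proof}
The evaluation map $M\times(V^\vee\setminus\{0\})\to\Hom(E,F)$ is smooth, and the maximal minors define in $\Hom(E,F)$ a reduced subscheme of codimension two. So, for general $\varphi$ the ideal $I\subset\mathcal S=\Sym V$ generated by $\mu_\varphi(F)$ has height at least two and is radical away from the origin. Its height cannot exceed two. By the Hilbert--Burch theorem \cite[Theorem~20.15]{Eis95}, $I$ has the minimal free resolution
\[
0\longrightarrow E\otimes\mathcal S(-d-1)\stackrel{\varphi}{\longrightarrow}F\otimes\mathcal S(-d)\longrightarrow I\longrightarrow0.
\]
Thus $\mathcal S/I$ is Cohen--Macaulay of dimension $n-2\ge1$ and generically reduced, hence reduced. So the set $Y_\varphi$ determines $I$. By the uniqueness of minimal resolutions, $I$ determines the $\Gamma$-orbit of $\varphi$.
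\end{proof}

\subsection{The divisor of a fat point}
\label{ss:divisor}
Let $Z\subset\PP$ be a fat point of length $d+1$ supported at $p$. Write $Z=\Spec\Lambda$, and let $\fm\subset\Lambda$ be the maximal ideal. Then $\fm^{d+1}=0$, and the \emph{embedding dimension} of $Z$ is $\dim\fm/\fm^2$. Choose a decomposition
\[
V=\Bbbk x\oplus B,
\]
where $B$ consists of the linear forms vanishing at $p$. Setting $x=1$ and restricting to $Z$ we get a surjective algebra homomorphism
\[
\rho\colon\Sym V\longrightarrow\Lambda,\qquad\rho(x)=1,\qquad\rho(B)\subset\fm.
\]
Fix a basis of $\Lambda$ and put
\[
h_Z(\varphi)=\det(\rho\circ\mu_\varphi\colon F\to\Lambda).
\]
The map $\rho\circ\mu_\varphi$ is the restriction $F\to H^0(Z,\OOO_Z(d))$ written in a trivialization. So, up to a nonzero factor, $h_Z$ depends only on $Z$. By \eqref{eq:transform} one has $h_Z\in\Bbbk[M]_\chi=H^0(X,L)$, and Lemma~\ref{lem:delta} below shows that $h_Z\neq0$. We let
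\[
D_Z=\{h_Z=0\}\in|L|\qquad\text{and}\qquad U_Z=X\setminus D_Z.
\]
For $g\in\PGL(V)$ one has $g(D_Z)=D_{g(Z)}$.

\section{Compactifications attached to fat points}
\label{sec:fat}
This section is devoted to Theorem~\ref{thm:B}. We keep the notation of \ref{ss:divisor}.

\subsection{Proof of Theorem~\ref{thm:B}\ref{thm:B:i}}
\label{ss:chart}
We present $U_Z$ as a slice for a unipotent group action on an affine space. Take
\[
F=\Lambda,\qquad E=\fm,\qquad f_0=1,\qquad f_i=e_i\quad(1\le i\le d).
\]
Regard $\Lambda\otimes B$ as a $\Lambda$-module via the first factor. Consider the $\Lambda$-linear surjection
\[
\varepsilon\colon\Lambda\otimes B\longrightarrow\fm,\qquad f\otimes z\longmapsto f\rho(z),
\]
and the set of its $\Bbbk$-linear sections
\[
\Sigma=\{\sigma\in\Hom_\Bbbk(\fm,\Lambda\otimes B)\mid\varepsilon\circ\sigma=\id_\fm\}.
\]
This is an affine space of dimension $d\bigl((d+1)(n-1)-d\bigr)=N+d$. The unipotent group $1+\fm$, which is isomorphic to $\A^d$ as a variety, acts on $\Sigma$ via
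\[
(u\cdot\sigma)(e)=u\,\sigma(u^{-1}e).
\]
For $\sigma\in\Sigma$ define $\varphi_\sigma\in M$ and $\delta(\sigma)\in\Lambda$ by
\[
\varphi_\sigma(e)=e\otimes x-\sigma(e),\qquad\delta(\sigma)=\rho\bigl(\mu_{\varphi_\sigma}(1)\bigr).
\]
Finally, put $\Sigma_1=\{\sigma\in\Sigma\mid\delta(\sigma)=1\}$.

\begin{lem}
\label{lem:delta}
For $\sigma\in\Sigma$ and $u\in1+\fm$ the following hold.
\begin{enumerate}
\item
\label{lem:delta:i}
One has $\delta(\sigma)\in1+\fm$, and $\rho\circ\mu_{\varphi_\sigma}\colon\Lambda\to\Lambda$ is the multiplication by $\delta(\sigma)$. In particular, $h_Z(\varphi_\sigma)\ne0$.
\item
\label{lem:delta:ii}
One has $\delta(u\cdot\sigma)=u^{-1}\delta(\sigma)$. Hence the action map $(1+\fm)\times\Sigma_1\to\Sigma$ is an isomorphism.
\end{enumerate}
\end{lem}

\begin{proof}
\ref{lem:delta:i} Modulo the ideal generated by $B$ we have $\mu_{\varphi_\sigma}(1)=x^d$, so $\delta(\sigma)\in1+\fm$. Applying $\rho$ to the entries of $\varphi_\sigma$ gives a map $E\otimes\Lambda\to F\otimes\Lambda$ of free modules over the second factor $\Lambda$. Modulo $\fm$ this is the inclusion $E\subset F$. By Nakayama's lemma its cokernel is generated by the class of $1\otimes1$.

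Consider the two $\Lambda$-linear maps $F\otimes\Lambda\to\Lambda$ given by
\[
f\otimes\lambda\longmapsto\rho(\mu_{\varphi_\sigma}(f))\lambda\qquad\text{and}\qquad f\otimes\lambda\longmapsto\delta(\sigma)f\lambda.
\]
Both vanish on the image of $E\otimes\Lambda$, the first by \eqref{eq:syzygy} and the second because $e-\varepsilon(\sigma(e))=0$. They agree on $1\otimes1$, so they are equal.

\ref{lem:delta:ii} The multiplication by $u$ is unipotent on both $E$ and $F$, and $\varphi_{u\cdot\sigma}=(u,u)\cdot\varphi_\sigma$. Evaluating \eqref{eq:transform} at $1$ and using \ref{lem:delta:i} we get $\delta(u\cdot\sigma)u=\delta(\sigma)$. The inverse of the action map is $\sigma\mapsto(\delta(\sigma)^{-1},\,\delta(\sigma)\cdot\sigma)$.
\end{proof}

\begin{prop}
\label{prop:slice}
The morphism $\Sigma_1\to U_Z$, $\sigma\mapsto\pi(\varphi_\sigma)$, is an isomorphism.
\end{prop}

\begin{proof}
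By Lemma~\ref{lem:delta}\ref{lem:delta:ii}, $\Sigma_1$ is smooth and irreducible. Since $U_Z$ is smooth and the characteristic is zero, it suffices to check that our morphism is bijective.

Let $\varphi\in M$ satisfy $h_Z(\varphi)\ne0$, and put $b=\rho\circ\mu_\varphi\in\GL(F)$. Write
\[
(b\otimes\id_V)(\varphi(e))=a(e)\otimes x-\tau(e)
\]
with linear maps $a\colon\fm\to\Lambda$ and $\tau\colon\fm\to\Lambda\otimes B$. By \eqref{eq:syzygy} we have $a=\varepsilon\circ\tau$, so $a(\fm)\subset\fm$. Since $b$ is surjective, some maximal minor of $\varphi$ does not vanish at $p$. Hence the coefficient of $x$ in $\varphi$ is injective, and so is $a$. Thus $a\in\GL(E)$, $\sigma=\tau\circ a^{-1}$ lies in $\Sigma$, and $\varphi_\sigma=(a,b)\cdot\varphi$. By \eqref{eq:transform} the map $\rho\circ\mu_{\varphi_\sigma}$ is the scalar $\det b/\det a$. So $\delta(\sigma)$ is a scalar which lies in $1+\fm$, that is, $\sigma\in\Sigma_1$. This proves surjectivity.

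Suppose now that $\varphi_{\sigma'}=(a,b)\cdot\varphi_\sigma$ with $\sigma,\sigma'\in\Sigma_1$. Both $\rho\circ\mu_{\varphi_\sigma}$ and $\rho\circ\mu_{\varphi_{\sigma'}}$ are the identity, so $b$ is a scalar by \eqref{eq:transform}. Comparing the coefficients of $x$ we see that $a$ is the same scalar. Hence $(a,b)$ is trivial in $\Gamma$, and $\sigma=\sigma'$.
\end{proof}

Lemma~\ref{lem:delta} and Proposition~\ref{prop:slice} give $U_Z\times\A^d\cong\Sigma\cong\A^{N+d}$. To cancel the factor $\A^d$ we compare two slices of the same action, in the spirit of Danielewski's fiber product trick. The next proposition completes the proof of Theorem~\ref{thm:B}\ref{thm:B:i}.

\begin{prop}
\label{prop:cancel}
If $\dim\fm/\fm^2\le n-2$, then $\Sigma_1\cong\A^N$.
\end{prop}

\begin{proof}
Since $\dim B=n-1$, we can write $B=B'\oplus\Bbbk y$ so that $\rho(B')$ generates the ideal $\fm$. The sections with values in $\Lambda\otimes B'$ then form a nonempty affine subspace $\Sigma'\subset\Sigma$ stable under $1+\fm$. Put $\Sigma'_1=\Sigma'\cap\Sigma_1$. Lemma~\ref{lem:delta}\ref{lem:delta:ii} gives
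\begin{equation}
\label{eq:sigma-prime}
\Sigma'_1\times\A^d\cong\Sigma'.
\end{equation}

Choose $\eta\in\Lambda\otimes B'$ with $\varepsilon(\eta)=\rho(y)$. There is a decomposition of $\Lambda$-modules
\[
\Lambda\otimes B=(\Lambda\otimes B')\oplus\Lambda\cdot(1\otimes y-\eta),
\]
where the second summand is free of rank one and is killed by $\varepsilon$. Therefore $\Sigma\cong\Sigma'\times\Hom_\Bbbk(\fm,\Lambda)$, and the projection $\pr\colon\Sigma\to\Sigma'$ commutes with $1+\fm$. Let
\[
\Sigma_2=\pr^{-1}(\Sigma'_1)\cong\Sigma'_1\times\A^{d(d+1)}.
\]
By Lemma~\ref{lem:delta}\ref{lem:delta:ii}, the morphisms
\[
\Sigma_1\to\Sigma_2,\quad\sigma\mapsto\delta(\pr\sigma)\cdot\sigma,\qquad\text{and}\qquad\Sigma_2\to\Sigma_1,\quad\sigma\mapsto\delta(\sigma)\cdot\sigma,
\]
are well defined and inverse to each other. Together with \eqref{eq:sigma-prime} this yields
\[
\Sigma_1\cong\Sigma'_1\times\A^{d}\times\A^{d^2}\cong\Sigma'\times\A^{d^2}\cong\A^N.\qedhere
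\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}\ref{thm:B:ii}}
\label{ss:Torelli}
We read off from $D_Z$ a homogeneous version of the Macaulay inverse system of $Z$. Define a polynomial map $\omega\colon V\to\Lambda$ by
\[
\omega(cx-z)=\sum_{k=0}^dc^{d-k}\rho(z)^k,\qquad c\in\Bbbk,\quad z\in B.
\]
Since $\fm^{d+1}=0$, for $v=cx-z$ with $c\ne0$ one has $\omega(v)=c^{d+1}\rho(v)^{-1}$. Consider the space of polynomial functions on $V$
\[
A_Z=\{\lambda\circ\omega\mid\lambda\in\Lambda^\vee\}.
\]
The function $\lambda\circ\omega$ records the values of $\lambda\circ\rho$ on the powers $z^k$ with $z\in B$ and $k\le d$, while the values on higher powers are zero. In characteristic zero the powers span $\Sym B$. Hence $\lambda\circ\omega$ determines the functional $\lambda\circ\rho$ on $\Sym B$. In particular, $\dim A_Z=d+1$.

\begin{lem}
\label{lem:inverse-system}
The divisor $D_Z$ determines $A_Z$. In particular, $A_Z$ does not depend on the choice of $x$.
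\end{lem}

\begin{proof}
The divisor $D_Z$ determines $h_Z$ up to a nonzero factor. For $v_0,\dots,v_d\in V$ define $\varphi\in M$ by
\[
\varphi(e_i)=f_i\otimes v_i-f_0\otimes v_0,\qquad i=1,\dots,d.
\]
Then $\mu_\varphi(f_i)=\prod_{j\ne i}v_j$ for $i=0,\dots,d$. Suppose that $v_i=c_ix-z_i$ with all $c_i\ne0$, and put $u=\rho(v_0\cdots v_d)$. We have $\rho(\mu_\varphi(f_i))=u\rho(v_i)^{-1}$, and the multiplication by $u$ on $\Lambda$ has determinant $(c_0\cdots c_d)^{d+1}$. Consequently,
\[
h_Z(\varphi)=\det\bigl(\omega(v_0),\dots,\omega(v_d)\bigr)=\det\bigl(\omega_j(v_i)\bigr)_{0\le i,j\le d},
\]
where the coordinates $\omega_0,\dots,\omega_d$ of $\omega$ form a basis of $A_Z$. By continuity this holds for all $v_i$. As a function on $V^{d+1}$, the right hand side is the nonzero decomposable tensor $\omega_0\wedge\dots\wedge\omega_d$. The line spanned by this tensor determines $A_Z$.
\end{proof}

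\begin{proof}[Proof of Theorem~\xref{thm:B}\xref{thm:B:ii}]
By Lemma~\ref{lem:inverse-system} we have $A_Z=A_{Z'}$. Let $p'$ be the support of $Z'$, and let $I=\ker\rho\cap\Sym B$ be the ideal of $Z$ in the chart $x=1$.

Assume that $p'\neq p$, and represent $p'$ by a vector of $V^\vee$. The functional $\beta\colon B\to\Bbbk$, $z\mapsto z(p')$, is nonzero. Taking for $\lambda$ the residue map of $Z'$ we see that $A_{Z'}$ contains the function $v\mapsto v(p')^d$. So this function equals $\lambda\circ\omega$ for some $\lambda\in\Lambda^\vee$. Comparing the coefficients of the powers of $c$ we get
\[
\lambda(\rho(z^k))=\gamma_k\beta(z)^k\qquad\text{for all }z\in B,\ k\ge0,
\]
with constants $\gamma_k$, where $\gamma_d=(-1)^d$ and $\gamma_k=0$ for $k>d$. Thus $\lambda\circ\rho=\lambda'\circ\theta$ on $\Sym B$, where
\[
\theta\colon\Sym B\to\Bbbk[t],\quad z\mapsto\beta(z)t,\qquad\text{and}\qquad\lambda'(t^k)=\gamma_k.
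\]
The homomorphism $\theta$ is the restriction to the line $\ell$ through $p$ and $p'$. So $\theta(I)=(t^j)$, where $j$ is the length of $Z\cap\ell$. This ideal is killed by $\lambda'$, and $\lambda'(t^d)\ne0$. Hence $j\ge d+1$ and $Z\subset\ell$, contrary to our assumption.

Therefore $p'=p$, and we may use the same $x$ and $B$ for both fat points. As noted in \ref{ss:Torelli}, $A_Z$ then determines the space of functionals $\lambda\circ\rho$ on $\Sym B$. Their common kernel is $I$. So $Z=Z'$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}\ref{thm:B:iii}}
\label{ss:autX}
In view of Theorem~\ref{thm:B}\ref{thm:B:ii} and the equality $g(D_Z)=D_{g(Z)}$, it remains to see that $\Aut(X)=\PGL(V)$. This is Proposition~\ref{prop:autX} below. The computation of vector fields in the first lemma is a special case of \cite[Theorem~B]{BBFR25}; we include the short argument.

\begin{lem}
\label{lem:aut0}
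One has $\Aut^0(X)=\PGL(V)$.
\end{lem}

\begin{proof}
Every point of $\PP$ supports a fat point of length $d+1\ge3$ which is not contained in a line. So $\PGL(V)$ acts effectively on $X$ by Theorem~\ref{thm:B}\ref{thm:B:ii}.

On $M^{\s}$ there is a $\Gamma$-equivariant exact sequence
\[
0\longrightarrow\Lie(\Gamma)\otimes\OOO\longrightarrow M\otimes\OOO\longrightarrow\pi^*T_X\longrightarrow0.
\]
By \eqref{eq:codim} we have $H^0(M^{\s},\OOO)=\Bbbk[M]$ and $H^1(M^{\s},\OOO)=0$. Since $\Gamma$ is reductive, every vector field on $X$ comes from a $\Gamma$-equivariant polynomial map $M\to M$. Such a map commutes with the scalars, so it is linear. By Schur's lemma it lies in $\End(V)$. The identity induces the zero vector field. Hence $\dim H^0(X,T_X)\le n^2-1$.
\end{proof}

\begin{lem}
\label{lem:centralizer}
The centralizer of $\PGL(V)$ in $\Aut(X)$ is trivial.
\end{lem}

\begin{proof}
For a line $\ell\subset\PP$ consider the open set $U_\ell=\{\xi\in X\mid Y_\xi\cap\ell=\emptyset\}$. Write $V=V_1\oplus V_2$, where $V_2$ consists of the forms vanishing on $\ell$, and write accordingly $\varphi=\varphi_1+\varphi_2$. The condition $Y_\varphi\cap\ell=\emptyset$ means that $\varphi_1$ and its maximal minors give an exact sequence
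\[
0\longrightarrow E\otimes\OOO_\ell(-1)\longrightarrow F\otimes\OOO_\ell\longrightarrow\OOO_\ell(d)\longrightarrow0.
\]
Such a sequence identifies $F$ with $\Sym^dV_1$, and $E$ with the kernel of the multiplication $\Sym^dV_1\otimes V_1\to\Sym^{d+1}V_1$. Hence these $\varphi_1$ form a single $\Gamma$-orbit. This orbit lies in $M^{\s}$, since $h_Z(\varphi_1)\ne0$ for a fat point $Z\subset\ell$ of length $d+1$. Let $o_\ell\in U_\ell$ be its image.

Let $\lambda(t)\in\GL(V)$ act trivially on $V_1$ and as the scalar $t$ on $V_2$. Then
\[
U_\ell=\{\xi\in X\mid\lim_{t\to0}\lambda(t)\xi=o_\ell\}.
\]
Indeed, the inclusion $\subset$ follows from $\lambda(t)\varphi=\varphi_1+t\varphi_2$. The opposite inclusion holds because $U_\ell$ is a $\lambda$-stable open neighborhood of $o_\ell$.

Let $g\in\Aut(X)$ commute with $\PGL(V)$. Then $g(U_\ell)$ is the set of points with limit $g(o_\ell)$. The nonempty open sets $U_\ell$ and $g(U_\ell)$ meet, so $g(o_\ell)=o_\ell$ and $g(U_\ell)=U_\ell$. This is true for all $\ell$. Thus for every $\xi\in X$ the sets $Y_\xi$ and $Y_{g(\xi)}$ meet the same lines. A closed subset of $\PP$ of codimension two is the complement of the union of the lines which miss it. By Lemma~\ref{lem:HB} we get $g(\xi)=\xi$ for all $\xi\in X^\circ\cap g^{-1}(X^\circ)$. Hence $g=\id$.
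\end{proof}

\begin{prop}
\label{prop:autX}
If $n\ge4$ or $d\ge4$, then $\Aut(X)=\PGL(V)$.
\end{prop}

\begin{proof}
Suppose that $g\in\Aut(X)\setminus\PGL(V)$. By Lemmas~\ref{lem:aut0} and~\ref{lem:centralizer}, the conjugation by $g$ is an outer automorphism of $\PGL(V)$. Fix a basis $x,z_1,\dots,z_{n-1}$ of $V$, and let $B=\langle z_1,\dots,z_{n-1}\rangle$. After multiplying $g$ by an element of $\PGL(V)$ we may assume that this automorphism is the inverse transpose. Then $g$ conjugates the one-parameter subgroup
\[
\lambda(t)=\operatorname{diag}(t^{n-1},t^{-1},\dots,t^{-1})\in\SL(V),
\]
acting on $X$, to its inverse. So the set of weights of $\lambda$ in $H^0(X,-K_X)$ is symmetric about zero.

A line bundle on $X$ has at most one $\SL(V)$-linearization. Hence $H^0(X,-K_X)\cong\Bbbk[M]_{\chi^n}$ as $\SL(V)$-modules. Write $\varphi=\varphi_x+\varphi_B$ according to $V=\Bbbk x\oplus B$. Let $h\in\Bbbk[M]_{\chi^n}$ be nonzero and homogeneous of degree $j$ in $\varphi_x$. Its total degree is $nd(d+1)$, so
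\[
h(\lambda(t)\varphi)=t^{\,n(j-d(d+1))}h(\varphi).
\]
Since always $j\ge0$, the symmetry of the weights forces
\begin{equation}
\label{eq:weights}
j\le2d(d+1).
\end{equation}

Put $k_1=\lceil d/2\rceil$ and $k_2=\lfloor d/2\rfloor$. Let $Z$ be the fat point of length $d+1$ with the ideal
\[
(z_1z_2,\ z_1^{k_1+1},\ z_2^{k_2+1},\ z_3,\dots,z_{n-1}).
\]
The coefficient of $x^{d-k}z_i^k$ in a maximal minor of $\varphi$ is homogeneous of degree $k$ in $\varphi_B$. So $h_Z$ is homogeneous in $\varphi_B$ of degree
\[
w=\binom{k_1+1}{2}+\binom{k_2+1}{2}\le\frac{(d+1)^2}{4}.
\]
Applying \eqref{eq:weights} to $h=h_Z^n$, for which $j=n(d(d+1)-w)$, we obtain
\[
(n-2)d(d+1)\le nw\le\frac{n(d+1)^2}{4},\qquad\text{hence}\qquad(3n-8)d\le n.
\]
Since $d\ge2$, this gives $n=3$ and $d\le3$, a contradiction.
\end{proof}

\begin{srem}
Some restriction on $(n,d)$ is necessary: by \cite{Men24} one has $\Aut(X_{3,2})\cong\PGL_3(\Bbbk)\rtimes\ZZ/2\ZZ$.
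\end{srem}

\section{Automorphism groups and moduli of minimal compactifications}
\label{sec:aut}
Theorem~\ref{thm:B} reduces Theorem~\ref{thm:A} to the following statement of projective geometry.

\begin{thm}
\label{thm:fat-points}
Let $G$ and $S=\PP(R)$ be as in Theorem~\xref{thm:A}. There exist an integer $n\ge4$, a closed embedding $G\subset\PGL_n(\Bbbk)$, and a flat family of fat points $Z_s\subset\PP^{n-1}$, $s\in S$, of embedding dimension $n-2$, such that for all $s,s'\in S$
\[
\{g\in\PGL_n(\Bbbk)\mid g(Z_s)=Z_{s'}\}=\{g\in G\mid gs=s'\}.
\]
\end{thm}

We prove it in subsection~\ref{ss:proofA}, after three lemmas.

\subsection{Orthogonal groups as stabilizers}
\label{ss:orthogonal}
Since $\GL_k(\Bbbk)$ embeds in $\Orth_{2k}(\Bbbk)$, we may fix a closed embedding
\[
G\subset H=\Orth_m(\Bbbk)=\{A\in\Mat_m(\Bbbk)\mid A^{\rt}A=1\},\qquad m\ge2.
\]
Let $W=\Mat_m(\Bbbk)\oplus\Bbbk^2$, and write its points as $t=(w,u,v)$. The group $H$ acts on $W$ via $A\cdot(w,u,v)=(Aw,u,v)$. We denote by $\Bbbk[W]_r$ the space of forms of degree $r$ on $W$. The first two lemmas are standard.

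\begin{lem}
\label{lem:induction}
There exist a finite-dimensional $H$-module $R'$ and a $G$-equivariant embedding $S\subset\PP(R')$ such that any element of $H$ which sends a point of $S$ into $S$ belongs to $G$.
\end{lem}

\begin{proof}
The variety $H\times^GS$ is the projectivization of the homogeneous vector bundle $H\times^GR$ over $H/G$. So it carries an $H$-linearized line bundle which is ample over $H/G$. By Chevalley's theorem \cite[5.1 and 6.8]{Bor91}, $H/G$ is an orbit in the projectivization of an $H$-module, and so it carries an $H$-linearized ample line bundle. A suitable product of powers of these two bundles is very ample on $H\times^GS$. A large enough finite-dimensional $H$-stable space of its sections defines an $H$-equivariant locally closed embedding $H\times^GS\hookrightarrow\PP(R')$. We identify $S$ with the fiber over the base point of $H/G$. An element of $H\setminus G$ moves this fiber to a different one.
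\end{proof}

\begin{lem}
\label{lem:forms}
For all sufficiently large $r$ the $H$-module $R'$ embeds in $\Bbbk[W]_r$.
\end{lem}

\begin{proof}
The module $R'$ embeds in $\Bbbk[H]^{\oplus j}$ for some $j$. The restriction $\Bbbk[\Mat_m]\to\Bbbk[H]$ is a surjection of $H$-modules, and $H$ is linearly reductive. Hence $R'$ embeds in
\[
\Bbbk[\Mat_m]^{\oplus j}\cong\bigoplus_{i=0}^{j-1}\Bbbk[\Mat_m]\,v^i.
\]
For large $r$ the image consists of polynomials in $w$ and $v$ of degree at most $r$. It remains to homogenize them by means of the invariant variable $u$.
\end{proof}

Let $q_1,\dots,q_K$, where $K=m(m+1)/2$, be the entries of the matrix $w^{\rt}w$ on and above the diagonal. These are the scalar products $(w_i,w_j)$, $i\le j$, of the columns of $w$. The quadratic form $q=\tr(w^{\rt}w)+u^2+v^2$ on $W$ is nondegenerate. Choose $e$ with $2e>K+4$ and put
\[
\Phi=u^2+u^3+u^3v+\sum_{\nu=1}^Ku^{\nu+2}q_\nu+q^e\in\Bbbk[W]^H.
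\]
The summands are homogeneous of pairwise distinct degrees $2,3,4,5,\dots,K+4,2e$.

Let $n=m^2+4$, and let $\PP^{n-1}=\PP(\Bbbk\oplus W\oplus\Bbbk)$ have homogeneous coordinates $(x:t:y)$. The action on the middle summand embeds $H$ in $\PGL_n(\Bbbk)$. Let $Q\subset\PP^{n-1}$ be the closure of the graph $\{(1:t:\Phi(t))\mid t\in W\}$. This is an irreducible hypersurface of degree $2e$ passing through $p=(1:0:0)$.

\begin{lem}
\label{lem:hypersurface}
The stabilizer of the pair $(Q,p)$ in $\PGL_n(\Bbbk)$ is $H$.
\end{lem}

\begin{proof}
Clearly, $H$ preserves $Q$ and $p$. The equation of $Q$ is
\[
yx^{2e-1}=x^{2e}\Phi(t/x).
\]
The point $p_\infty=(0:0:1)$ has multiplicity $2e-1$ on $Q$, and its tangent cone is $x^{2e-1}=0$. The part of $Q$ where $x\ne0$ is smooth. On the hyperplane $x=0$ the equation becomes $q(t)^e=0$. Since $q$ is nondegenerate, the points of $Q\setminus\{p_\infty\}$ on this hyperplane have multiplicity at most $e<2e-1$.

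Thus any $g$ preserving $Q$ fixes $p_\infty$ and preserves the hyperplane $x=0$. If $g$ also fixes $p$, then in the chart $x=1$ it has the form
\[
g(t,y)=(At,\ \alpha y+l(t)),\qquad A\in\GL(W),\quad\alpha\in\Bbbk^\times,\quad l\in W^\vee,
\]
and $\Phi\circ A=\alpha\Phi+l$. Compare the homogeneous components. Degree one gives $l=0$. Degrees two and three give $(u\circ A)^2=\alpha u^2$ and $(u\circ A)^3=\alpha u^3$, whence $u\circ A=u$ and $\alpha=1$. The next degrees give $v\circ A=v$ and $q_\nu\circ A=q_\nu$ for all $\nu$.

So $A$ preserves the subspace $\Mat_m(\Bbbk)=\{u=v=0\}$. It also preserves the common kernel $\Bbbk^2$ of the quadratic forms $q_\nu$, and acts trivially on it. Inside $\Mat_m(\Bbbk)$, the matrices concentrated in the $i$th column form the common kernel of the forms $(w_j,w_j)$, $j\ne i$. Hence
\[
A(w_1,\dots,w_m)=(A_1w_1,\dots,A_mw_m)
\]
for some matrices $A_i$. The invariance of all $(w_i,w_j)$ means that $A_i^{\rt}A_j=1$ for all $i,j$. Therefore $A_1=\dots=A_m\in H$.
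\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}
\label{ss:proofA}
We cut the required fat points out of a large infinitesimal neighborhood of $p$ in $Q$.

\begin{proof}[Proof of Theorem~\xref{thm:fat-points}]
By Lemmas~\ref{lem:induction} and~\ref{lem:forms} we have $S\subset\PP(R')\subset\PP(\Bbbk[W]_r)$ for some $r>4e^2$. Let $\fn\subset\Bbbk[W]$ be the ideal of the origin. For $s=[f]\in\PP(R')$ put
\[
\Lambda_s=\Bbbk[W]/(\Bbbk f+\fn^{r+1}),
\]
and let $Z_s\subset Q$ be the image of $\Spec\Lambda_s$ under the embedding $t\mapsto(1:t:\Phi(t))$. This is a fat point at $p$ of embedding dimension $\dim W=n-2$. The algebras $\Lambda_s$ are the fibers of a vector bundle on $\PP(R')$, namely the quotient of $(\Bbbk[W]/\fn^{r+1})\otimes\OOO$ by $\OOO(-1)$. So the family is flat. By construction, $Z_s$ determines $s$, and $g(Z_s)=Z_{gs}$ for $g\in H$.

We claim that $Q$ is the only hypersurface of degree $2e$ containing $Z_s$. Indeed, let a form $\Psi$ of degree $2e$ vanish on $Z_s$. The polynomial $\Psi(1,t,\Phi(t))$ lies in $\fn^r$ and has degree at most $4e^2<r$. So it is zero, and $\Psi$ is a scalar multiple of the equation of $Q$.

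Now let $s,s'\in S$, and let $g\in\PGL_n(\Bbbk)$ send $Z_s$ to $Z_{s'}$. Then $g(p)=p$, and $g(Q)=Q$ by the claim. By Lemma~\ref{lem:hypersurface} we have $g\in H$, and so $gs=s'$. Finally, $g\in G$ by Lemma~\ref{lem:induction}. The opposite inclusion is clear.
\end{proof}

\begin{proof}[Proof of Theorem~\xref{thm:A}]
Take the family $Z_s$ of Theorem~\ref{thm:fat-points}, and let $d+1$ be the common length of its members. Their embedding dimension is $n-2\ge2$, so $d\ge2$ and none of them is contained in a line. Put $X=X_{n,d}$ and $D_s=D_{Z_s}$. Then $G\subset\PGL_n(\Bbbk)=\Aut(X)$.

Locally on $S$ we can choose bases of $H^0(Z_s,\OOO_{Z_s}(d))$ depending regularly on $s$. The vector $h_{Z_s}\in H^0(X,L)$ then depends regularly on $s$ and is never zero. Hence $s\mapsto D_s$ is a morphism $S\to|L|$. It is $G$-equivariant, and it is injective by Theorem~\ref{thm:B}\ref{thm:B:ii}. Assertion~\ref{thm:A:i} follows from Theorem~\ref{thm:B}\ref{thm:B:i}. Assertion~\ref{thm:A:ii} follows from Theorems~\ref{thm:B}\ref{thm:B:iii} and~\ref{thm:fat-points}.
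\end{proof}

\begin{proof}[Proof of the Corollary]
For \ref{cor:i} take the trivial one-dimensional module $R$. For \ref{cor:iii} take the trivial group $G$ and embed the given variety in $\PP(R)$. For \ref{cor:ii} take $G=\PGL_{k+1}(\Bbbk)$. The Hilbert scheme embeds equivariantly in a Grassmannian, hence in $\PP(R_0)$ for an $\SL_{k+1}(\Bbbk)$-module $R_0$ on which the center acts by scalars. So it embeds equivariantly in $\PP(R)$ for the $G$-module $R=\Sym^{k+1}R_0$.
\end{proof}

\subsection{Two explicit families}
\label{ss:examples}
The dimension of $X$ in the proof above is very large. Much smaller examples come directly from Theorem~\ref{thm:B}. Recall that a fat point is \emph{curvilinear} if its embedding dimension is at most one.

\begin{scor}
\label{cor:index3}
Let $d\ge7$. The Fano variety $X_{3,d}$ of index three carries a family of minimal compactifications of $\A^{d(d+1)}$ whose isomorphism classes depend on at least $d-6$ parameters.
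\end{scor}

\begin{proof}
The curvilinear fat points of length $d+1$ in $\PP^2$ are the $d$-jets of smooth curve germs. They form an irreducible variety of dimension $d+2$, and those not contained in a line form a dense open subset. By Theorem~\ref{thm:B} the latter give minimal compactifications whose isomorphism classes are the orbits of the $8$-dimensional group $\PGL_3(\Bbbk)$.
\end{proof}

So the projective differential invariants of plane curves become moduli of compactifications of affine space. The second family is a counterpart, for pairs, of the correspondence of \cite{HT99}.

\begin{scor}
\label{cor:algebras}
Let $d\ge3$ and $X=X_{d+1,d}$. Every commutative local algebra $(\Lambda,\fm)$ of dimension $d+1$ with $\fm^2\ne0$ defines a minimal compactification $(X,D_\Lambda)$ of $\A^{d^3-d}$. Two such pairs are isomorphic if and only if the algebras are, and
\[
\Aut(X,D_\Lambda)\cong(1+\fm)\rtimes\Aut(\Lambda).
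\]
\end{scor}

\begin{proof}
Embed $Z=\Spec\Lambda$ in $\PP^d$ by all sections of $\OOO_Z$, so that $V=H^0(Z,\OOO_Z(1))\cong\Lambda$, and put $D_\Lambda=D_Z$. The fat point $Z$ spans $\PP^d$, and its embedding dimension is at most $d-1=n-2$. The projective equivalences between two such fat points are the isomorphisms of the pairs $(Z,\OOO_Z(1))$ taken up to scalars. Such an isomorphism consists of an isomorphism of algebras and a unit, and $\Lambda^\times/\Bbbk^\times\cong1+\fm$. Now apply Theorem~\ref{thm:B}.
\end{proof}

\begin{srem}
When the embedding dimension of $Z$ is $n-1$, we have proved only that $U_Z\times\A^d$ is an affine space. We do not know whether $U_Z$ itself always is. This case is not used in any of the applications above.
\end{srem}

\end{document}
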